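\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\OO}{{\cal O}}
\newcommand{\nrd}{\mathop{\rm nrd}}
\newcommand{\Nm}{\mathop{\rm Nm}}
\begin{document}

\begin{center}
\large \bf Birational geometry of linear quotients\\
of the same dimension
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vspace{0.3cm}

\begin{quote}\small
The quotients $V/G$ of the generically free representations of a
linear algebraic group $G$ are stably birational to each other.
A conjecture of Katsylo predicts that quotients of the same
dimension are birational. We disprove this prediction. For every
large prime $p\equiv 3\pmod 4$ we construct a complex reductive
group and a collection of its irreducible generically free
representations of dimension $4p$. One of them has a rational
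quotient. At least $p^{2p/3}$ others have pairwise non-birational
quotients, none of which is ruled. The proof combines the method of
maximal singularities with the arithmetic of definite quaternion
orders.

Bibliography: 24 titles.
\end{quote}

\section*{Introduction}

{\bf 0.1. Statement of the main result.} The ground field is $\C$.
A representation $V$ of a linear algebraic group $G$ is {\it
generically free} if a general vector has trivial stabilizer. We
write $V/G$ for any variety with the function field $\C(V)^G$. By
the no-name lemma \cite{BK,CTS}, for such $V$ and any representation
$U$ the field $\C(V\oplus U)^G$ is purely transcendental over
$\C(V)^G$. Hence for two generically free representations $V$, $W$
of dimension $d$ the varieties
$$
V/G\times{\mathbb A}^d\quad\mbox{and}\quad W/G\times{\mathbb A}^d
$$
are birational. Katsylo's conjecture \cite{Kat}, in its form for
quotients, says that the factor ${\mathbb A}^d$ can be cancelled.
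In particular, rationality of $V/G$ would depend only on $G$ and
$\dim V$. (The stronger, equivariant form of the conjecture was
disproved in \cite{RY}, see Subsection 0.4.)

Let us say that a variety $Y$ is {\it solid} if there is no dominant
rational map $Y\dashrightarrow B$ with $0<\dim B<\dim Y$ whose
general fibre is covered by rational curves. A solid variety of
dimension at least two is not ruled, and so is not rational.

{\bf Theorem 1.} {\it Let $p\equiv 3\pmod 4$ be a sufficiently large
prime. There exist a group $G=S\rtimes H$, where $S$ is
diagonalizable of dimension $2p+2$ and $H$ is finite of order $4p$,
and irreducible generically free representations
$$
V_0,V_1,\dots,V_s,\qquad s\geq p^{2p/3},
$$
of the group $G$, all of dimension $4p$, with the following
properties:

{\rm (i)} the variety $V_0/G$ is rational;

{\rm (ii)} the varieties $V_1/G,\dots,V_s/G$ are solid;

{\rm (iii)} no two of the varieties $V_i/G$ are birational.}

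{\bf Corollary 1.} (i) {\it Katsylo's conjecture for quotients is
false. The number of birational types of the quotients $V/G$, for
one group $G$ and one value of $\dim V$, can be arbitrarily large.}

(ii) {\it For $i\geq 1$ the field of invariants $\C(V_i)^G$ is not
rational, but becomes rational after adjoining $4p$ variables.}

{\bf Proof of the corollary.} The first claim is contained in
Theorem 1. For the second, apply the no-name lemma to
$V_i\oplus V_0$ in two ways. Q.E.D.

{\bf Remark 1.} The group $G$ is reductive, but it is neither finite
nor connected. We do not settle the conjecture for those two
subclasses of groups.\vspace{0.3cm}

{\bf 0.2. Admissible lattices.} Let $H$ be a finite group and $M$ a
$\Z[H]$-module which is free of finite rank $n$ over $\Z$. Set
$N={\rm Hom}(M,\Z)$. The group $H$ acts on the algebra $\C[M]$ of
Laurent polynomials and on its field of fractions $\C(M)$. The
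function fields of the quotients in Theorem 1 have the form
$\C(M)^H$. We call the lattice $M$ {\it admissible} if it satisfies
three conditions.

(L1) The rank $n\geq 4$ is even, $H$ acts freely on
$M\setminus\{0\}$, and some element of $H$ acts as $-1$.

(L2) The $H$-module $M$ has an automorphism, no eigenvalue of which
is a root of unity.

(L3) For any non-zero $a\in M$ and $u\in N$ there is an element
$h\in H$ such that
$$
|\langle ha,u\rangle|\geq 5.
$$

The essential condition is the last one. The geometric part of the
paper is the proof of the following fact.

{\bf Theorem 2.} {\it Let $M$ and $M'$ be admissible $H$-lattices.

{\rm (i)} Every variety with the function field $\C(M)^H$ is solid.

{\rm (ii)} If the fields $\C(M)^H$ and $\C(M')^H$ are isomorphic over
$\C$, then the $H$-module $M'$ is isomorphic to the twist of $M$ by
an automorphism of $H$.}\vspace{0.3cm}

{\bf 0.3. Plan of the proof of Theorem 1.} Let $p\geq 7$ be a prime,
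$p\equiv 3\pmod 4$, and let $\zeta$ be a primitive $p$-th root of
unity. Except in Sections 2 and 3, where $H$ is arbitrary, we take
$$
H=\langle\sigma,j\,|\,\sigma^p=j^4=1,\ j\sigma j^{-1}=\sigma^{-1}
\rangle .
$$
The elements $z=j^2$ and $\Phi=1+\sigma+\dots+\sigma^{p-1}$ are
central in $\Z[H]$. The ring
$$
\OO=\Z[H]/(1+z,\Phi)=\Z[\zeta]\oplus j\Z[\zeta]
$$
is an order in a totally definite quaternion algebra $D$ over the
field $k=\Q(\zeta+\zeta^{-1})$. Every non-zero left ideal
$I\subset\OO$ is an $H$-lattice of rank $2p-2$. The {\it class} of
$I$ is its isomorphism class as a module. We call $I$ {\it stably
free} if $I\oplus\OO\cong\OO\oplus\OO$.

{\bf Theorem 3.} {\it For $p$ sufficiently large there are at least
$16p^2\cdot p^{2p/3}$ classes of stably free left ideals of $\OO$
which are admissible $H$-lattices.}

{\bf Theorem 4.} {\it There is a group $G=S\rtimes H$, with $S$
diagonalizable of dimension $2p+2$, such that for every stably free
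left ideal $I\subset\OO$ there exists an irreducible generically free
representation $V_I$ of $G$ of dimension $4p$ with
$$
\C(V_I)^G\cong\C(I)^H.
$$
For $I=\OO$ this field is rational.}

The point of Theorem 4 is that $G$ is the same for all $I$. In
Sec.~1 we deduce Theorem 1 from Theorems 2--4 and prove Theorem 4.
Sec.~2 contains the local estimates, which are used in Sec.~3 to
prove Theorem 2. Theorem 3 is proved in Sec.~4.\vspace{0.3cm}

{\bf 0.4. Historical remarks.} Katsylo \cite{Kat} conjectured that
generically free representations of equal dimension are
equivariantly birational. Reichstein and Youssin \cite{RY} disproved
this by means of a determinant invariant, and further examples come
from the equivariant Burnside groups \cite{KT}. These are invariants
of the action and not of the quotient. For instance, when $G$ is
finite abelian, all the quotients are rational. As far as we know,
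the statement about quotients has remained open, and no linear
quotient over $\C$ was known to be stably rational and non-rational.
The classical obstructions to rationality of $V/G$, starting with
Saltman's work \cite{Sal} (see the survey \cite{CTS}), are stable
invariants, so they cannot distinguish two generically free
representations. The first stably rational non-rational varieties
were constructed in \cite{BCSS}; for recent work see \cite{TZ}.

The method of maximal singularities goes back to \cite{IM}. We use it
in the form of thresholds of canonical adjunction
\cite[Chapter 2]{Pukh}. Its closest application to tori is the work
of Cheltsov, Dubouloz and Kishimoto \cite{CDK} on equivariant solidity
of toric varieties. There maximal singularities are excluded by means
of a large finite group of translations. Here no translations are
available, and the condition (L3) is used instead. Multiplicities of
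Laurent polynomials were related to successive minima of polytopes by
Ambro and Ito \cite{AI}. Our Proposition 2.1 is an estimate of that
kind for an arbitrary divisorial valuation. Its proof uses the
standard comparison of Frobenius splittings with discrepancies
\cite{HW}.

That the orders attached to generalized quaternion groups have stably
free ideals which are not free was discovered by Swan \cite{Swan}.
Counting such ideals by the mass formula is due to Vign\'eras
\cite{Vig}. The rationality statement in Theorem 4 is related to
Klyachko's theorem on tori \cite{Kly}, and the argument with a conic
in Subsection 1.4 is of the type used for forms of $M_{0,n}$ in
\cite{FR}.

\section{The group and its representations}

This section begins with the reduction of Theorem 1 to Theorems 2--4.
The rest of it is the proof of Theorem 4.\vspace{0.3cm}

{\bf 1.1. Proof of Theorem 1.} Take the group $G$ of Theorem 4 and
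set $V_0=V_{\OO}$. Then $V_0/G$ is rational. For every admissible
stably free ideal $I$ the variety $V_I/G$ is solid by Theorem 2 (i),
so it is not birational to $V_0/G$. The group $H$ has two generators,
whence $|{\rm Aut}\,H|\leq 16p^2$. By Theorem 2 (ii), at most $16p^2$
classes of admissible ideals give the same birational type. By
Theorem 3 we obtain at least $p^{2p/3}$ distinct types.
Q.E.D.\vspace{0.3cm}

{\bf 1.2. Ideals with isomorphic quotients.} We first realize all
stably free classes by ideals with one and the same quotient module.

{\bf Lemma 1.1.} {\it Let $I$ be a stably free ideal and $d\geq 2$ an
integer. There are a left ideal $J\cong I$ and a non-zero element
$\alpha\in\OO$ such that $\OO/J\cong\OO/\OO\alpha$, and the order of
this module is prime to $d$.}

{\bf Proof.} The module $I$ is isomorphic to the kernel of a
surjection
$$
\OO\oplus\OO\to\OO,\quad (x,y)\mapsto x\alpha+y\beta .
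$$
Replacing $\alpha$ by $\alpha+t\beta$, $t\in\OO$, amounts to an
automorphism of $\OO\oplus\OO$. The finite ring $\OO/d\OO$ has stable
rank one \cite{Bass}: since $\OO\alpha+\OO\beta=\OO$, some element
$\alpha+t\beta$ is invertible modulo $d$. So we may assume that
$\alpha$ is invertible modulo $d$. Then $\alpha\neq 0$, and
$\OO/\OO\alpha$ is finite of order prime to $d$. The second
projection maps the kernel isomorphically onto
$$
J=\{y\in\OO\,|\,y\beta\in\OO\alpha\},
$$
and $y\mapsto y\beta$ induces an isomorphism
$\OO/J\to\OO/\OO\alpha$. Q.E.D.

The number of classes of ideals is finite. Let $I_1,\dots,I_r$
represent all the stably free classes.

{\bf Lemma 1.2.} {\it There are a finite $\OO$-module $A$ of order
prime to $2p$ and left ideals $J'_i\cong I_i$ such that
$\OO/J'_i\cong A$ for $i=1,\dots,r$.}

{\bf Proof.} Apply Lemma 1.1 successively to get $J_i$ and $\alpha_i$
such that the orders of the modules $A_i=\OO/\OO\alpha_i$ are prime
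to $2p$ and to each other. Let $\gamma_i$ be the product of all
$\alpha_l$, $l\neq i$, in any order, and set $J'_i=J_i\gamma_i$. The
module $\OO/J'_i$ has a filtration with the factors $A_l$, $l\neq i$,
and $\OO\gamma_i/J_i\gamma_i\cong A_i$. Their orders are pairwise
coprime, so it is isomorphic to $A=A_1\oplus\dots\oplus A_r$.
Q.E.D.\vspace{0.3cm}

{\bf 1.3. Construction of the group.} Set
$\theta=(1-z)(1-\sigma)\in\Z[H]$.

{\bf Lemma 1.3.} {\it The map $x\mapsto x\theta$ induces an
isomorphism of $\OO$ onto the left ideal
$$
\OO\theta=\{y\in\Z[H]\,|\,(1+z)y=\Phi y=0\}.
$$
In particular, $\Z[H]/\OO\theta$ is torsion free, of rank $2p+2$.}

{\bf Proof.} Let $C=\langle\sigma\rangle\times\langle z\rangle$, so
that $\Z[H]=\Z[C]\oplus j\Z[C]$. In the ring
$\Z[C]=\Z[\langle\sigma\rangle]\otimes\Z[\langle z\rangle]$ the common
kernel of $\Phi$ and $1+z$ is the tensor product of the two
augmentation ideals. It is generated by $\theta$, and the annihilator
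of $\theta$ is $(1+z,\Phi)$. Q.E.D.

Define the $H$-module
$$
X=A\oplus(\Z[H]/\OO\theta).
$$
Let $S={\rm Hom}(X,\C^*)$ be the diagonalizable group with the
character group $X$, and set $G=S\rtimes H$. Then $\dim S=2p+2$.

Fix $i$ and set $M=J'_i\theta\cong I_i$. In the exact sequence
$$
0\to A\to\Z[H]/M\to\Z[H]/\OO\theta\to 0
$$
the last term is a free abelian group, so there is a projection of
abelian groups $\Z[H]/M\to A$. As $|H|$ is invertible on $A$, we can
average the projection over $H$. Thus the sequence of $H$-modules
splits, and we get an equivariant surjection
$$
\chi\colon\Z[H]\to X
$$
with the kernel $M$.

Let $V$ be the vector space with the coordinates $x_h$, $h\in H$. We
let $S$ act on $x_h$ by the character $\chi(h)$, and let $H$ permute
the coordinates by left multiplication of the indices. Since $\chi$
is equivariant, this is a representation of $G$ of dimension $4p$.

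By Lemma 1.3, the difference of two distinct elements of $H$ does not
lie in $\OO\theta$. So the weights $\chi(h)$ are distinct. They are
permuted transitively by $H$, hence $V$ is irreducible.

Since $\chi$ is surjective, $S$ is a subgroup of the open torus of
$V$. It acts freely on that torus, with the quotient
${\rm Spec}\,\C[M]$, on which $H$ acts faithfully. Therefore $V$ is
generically free and
$$
\C(V)^G=\C(M)^H\cong\C(I_i)^H.
$$
This proves the first claim of Theorem 4.\vspace{0.3cm}

{\bf 1.4. The rational quotient.} Let $F_0$ be the field
$\C(M_0)$ of the $C$-lattice $M_0=\Z[\zeta]\subset\OO$.

{\bf Lemma 1.4.} {\it We have $F_0=\C(t_1,\dots,t_{p-1})$, where each
$t_i$ is an eigenvector of $C$, and the character of $t_1$ is
faithful.}

{\bf Proof.} As a $\langle\sigma\rangle$-module, $M_0$ is isomorphic
to the augmentation ideal, and $z$ acts on it as $-1$. So $F_0$ is
generated by the ratios of variables $x_i$, $i\in\Z/p$, which
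$\sigma$ permutes cyclically and $z$ inverts. Consider the
configuration $(x_0,\dots,x_{p-1},0,\infty)$ on ${\mathbb P}^1$. It
identifies $F_0$ with the function field of the moduli space
$M_{0,p+2}$, where $\sigma$ permutes the first $p$ points and $z$
interchanges the last two.

Let $B\subset B_1$ be the function fields of $M_{0,p}$ and
$M_{0,p+1}$. Since $p\geq 5$, the element $\sigma$ acts non-trivially
on $B$. So $B_1^{\sigma}$ is the function field of a conic over
$B^{\sigma}$. The $p$ marked points form a divisor of odd degree on
that conic, which is therefore a projective line. Thus $B_1=B(y)$
with $\sigma y=y$.

The space $M_{0,p+2}$ is birational to the fibre square of
$M_{0,p+1}$ over $M_{0,p}$. Hence $F_0=B(y',y'')$, where $\sigma$
fixes $y'$ and $y''$, while $z$ interchanges them and is trivial on
$B$. Set $t_{p-1}=y'-y''$. The field $B(y'+y'')$ is fixed by $z$ and
is $\sigma$-equivariantly isomorphic to $B_1$. Placing the last of the
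$p+1$ points at infinity, we see that
$$
B_1=\C(\xi_2/\xi_1,\dots,\xi_{p-1}/\xi_1),\qquad
\xi_l=\sum_i\zeta^{il}x_i .
$$
These $p-2$ generators are eigenvectors of $\sigma$ with non-trivial
eigenvalues. Take their images in $B(y'+y'')$ for
$t_1,\dots,t_{p-2}$, and then replace $t_1$ by $t_1t_{p-1}$. Q.E.D.

Since $\OO=M_0\oplus jM_0$, the field $\C(\OO)$ is freely generated
by the elements $t_i$ and $j(t_i)$, and $H$ acts linearly on the span
of each pair $t_i$, $j(t_i)$. For $i=1$ this action is faithful. By
the no-name lemma, $\C(\OO)^H$ is purely transcendental over
$\C(t_1,j(t_1))^H$. The last field is the function field of a
unirational complex surface, so it is rational. Theorem 4 is proved.

\section{Valuations and Newton polytopes}

In this section and the next one $H$ is any finite group and $M$ is
an admissible $H$-lattice. Here we compare the value of a divisorial
valuation on a Laurent polynomial with its log
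discrepancy.\vspace{0.3cm}

{\bf 2.1. Three types of valuations.} Set $T={\rm Spec}\,\C[M]$ and
$\K=\C(M)^H$. The monomial corresponding to $a\in M$ is denoted by
$x^a$. For the coordinates $x_1,\dots,x_n$ given by a basis of $M$
set
$$
\Omega=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n}.
$$
Let $h\in H$ be of order $e>1$. By (L1) all eigenvalues of $h$ on $M$
are primitive $e$-th roots of unity. Their collection is stable under
complex conjugation and $n$ is even, so $\det h=1$. Thus $\Omega$ is
a rational $n$-form of the field $\K$. Note also that $h$ has finitely
many fixed points on $T$ and no non-zero fixed vectors in $N$.

All valuations below are divisorial, with the value group $\Z$. For a
valuation $v$ of $\K$ set
$$
A(v)=1+v(\Omega).
$$
Choose a valuation $w$ of $\C(M)$ over $v$, so that $w|_{\K}=ev$,
where $e$ is the order of the inertia group. The ramification formula
reads
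\begin{equation}\label{ram}
1+w(\Omega)=eA(v).
\end{equation}
Define $u_w\in N$ by the equality $\langle a,u_w\rangle=w(x^a)$. If
$u_w=0$, then $w$ has a centre on $T$. We say that $v$ is of

--- {\it type I}, if $u_w\neq 0$,

--- {\it type II}, if $u_w=0$ and the centre of $w$ on $T$ is a
divisor,

--- {\it type III}, if $u_w=0$ and the centre has codimension at
least two.

The type does not depend on the choice of $w$.

{\bf Lemma 2.1.} {\it For the types I and II we have $e=1$. For the
type II we have $A(v)=1$, and for the type III we have $A(v)\geq 2$.}

{\bf Proof.} Assume that $e>1$, and let $h$ generate the inertia
group. The vector $u_w$ is fixed by $h$, so $u_w=0$. The centre of
$w$ is pointwise fixed by $h$, so it is a point $o\in T$ and $v$ is
of type III.

The element $h$ acts on ${\mathfrak m}_w/{\mathfrak m}_w^2$ by a
primitive $e$-th root of unity $\xi$. Choose local parameters
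$y_1,\dots,y_n$ at $o$ with $h(y_i)=\xi^{a_i}y_i$, $0<a_i<e$. The
collection of the numbers $a_i$ is stable under $a\mapsto e-a$, so
$\sum a_i=en/2$. We have $w(y_i)>0$ and $w(y_i)\equiv a_i\pmod e$,
whence $w(y_i)\geq a_i$. The form $\bigwedge dy_i/y_i$ has at most a
simple pole along $w$. Therefore
$$
eA(v)=1+w(dy_1\wedge\dots\wedge dy_n)\geq\sum w(y_i)\geq\frac{en}{2},
$$
and $A(v)\geq n/2\geq 2$. (This is the usual computation with ages
\cite{Reid}.)

If $e=1$ and $u_w=0$, then $A(v)$ is the log discrepancy of $w$ with
respect to the non-singular variety $T$. It equals 1 for the type II
and is at least 2 for the type III. Q.E.D.\vspace{0.3cm}

{\bf 2.2. The main estimate.} The group $H$ plays no part in the next
claim.

{\bf Proposition 2.1.} {\it Let $f\in\C[M]$ be a non-zero polynomial
with the Newton polytope $P$. Let $\delta>0$ be a number such that
$ta\notin P-P$ for all $t>\delta$ and all non-zero $a\in M$. Then for
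every valuation $w$ of $\C(M)$}
\begin{equation}\label{main}
0\leq w(f)-\min_{m\in P}\langle m,u_w\rangle\leq
\delta\,(1+w(\Omega)).
\end{equation}

{\bf Proof.} The left inequality is clear. Multiplying $f$ by a
monomial, we may assume that the minimum is attained at a vertex of
$P$ and that this vertex is the origin. Let $c\neq 0$ be the constant
term of $f$.

We pass to positive characteristic. Realize $w$ by a non-singular
divisor $E=\{\tau=0\}$ on a non-singular affine variety $U$, where
$U\setminus E$ is open in $T$. After shrinking $U$, its canonical
sheaf has a generator $\omega_U$, and each of the functions
$x_1,\dots,x_n$, $f$, $\Omega/\omega_U$ is a power of $\tau$ times a
unit. Spread these data out over a finitely generated subring of
$\C$, in which the non-zero coefficients of $f$ are invertible, and
take the geometric fibre over a general closed point. The numbers
$w(x_i)$, $w(f)$, $w(\Omega)$ and the polytope $P$ do not change. So
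we may assume that the ground field is algebraically closed of
characteristic $\ell>0$.

Let $q$ be a power of $\ell$ and ${\cal C}_q$ the corresponding
iterate of the Cartier operator on rational $n$-forms
\cite[Sec.~1.3]{BrK}. It is additive, satisfies
${\cal C}_q(\varphi^q\eta)=\varphi\,{\cal C}_q(\eta)$, and preserves
the forms regular at the generic point of $E$. Hence
\begin{equation}\label{cartier}
w({\cal C}_q\eta)\geq\left\lfloor\frac{w(\eta)}{q}\right\rfloor>
\frac{w(\eta)}{q}-1 .
\end{equation}
Moreover, ${\cal C}_q(x^m\Omega)$ equals $x^{m/q}\Omega$ for
$m\in qM$, and equals zero otherwise.

Let $b$ be a positive integer with $b\delta<q$. The exponents of
$f^b$ lie in $bP\subset b(P-P)$. By the choice of $\delta$, none of
them is of the form $qa$ with $0\neq a\in M$. Since the origin is a
vertex of $P$, the constant term of $f^b$ is $c^b$. Thus
$$
{\cal C}_q(f^b\Omega)=c^{b/q}\Omega ,
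$$
and (\ref{cartier}) gives
$$
1+w(\Omega)>\frac{b\,w(f)+w(\Omega)}{q}.
$$
Now let $q\to\infty$, taking for $b$ the largest possible value. Then
$b/q\to 1/\delta$, and we obtain (\ref{main}). Q.E.D.

In particular, (\ref{ram}) and (\ref{main}) show that $A(v)\geq 0$
for every valuation $v$ of $\K$.

\section{Exclusion of maximal singularities}

We now prove Theorem 2. We show that the threshold of canonical
adjunction of a mobile linear system can be read off from its Newton
polytope. Both claims of the theorem follow from
this.\vspace{0.3cm}

{\bf 3.1. Normalized linear systems.} By a {\it system} we mean a
$\C$-linear subspace $L\subset\K$ with $2\leq\dim L<\infty$. Set
$v(L)=\min\{v(f)\,|\,0\neq f\in L\}$. On a non-singular projective
model $Y$ of the field $\K$ the subspace $L$ defines a mobile linear
system, the divisors of which are linearly equivalent to
$$
D_L=-\sum_E v_E(L)E.
$$
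Here $E$ runs through the prime divisors on $Y$. Let $L^d$ be the
span of all products of $d$ elements of $L$. For $c\in\K^*$ we have
$v(cL^d)=v(c)+d\,v(L)$.

We call $L$ {\it normalized} if $L\subset\C[M]^H$ and the elements of
$L$ have no non-invertible common factor in $\C[M]$.

{\bf Lemma 3.1.} {\it For every system $L$ there are $c\in\K^*$ and
$d\geq 1$ such that the system $cL^d$ is normalized.}

{\bf Proof.} The ring $\C[M]$ is factorial. So there is an element
$b\in\C(M)^*$, unique up to a unit of $\C[M]$, such that
$bL\subset\C[M]$ has no common factor. By uniqueness, $h(b)/b$ is a
unit for every $h\in H$. It remains to take $d=|H|$ and
$c=\prod_{h\in H}h(b)$. Q.E.D.

Let $L$ be normalized and $P$ the Newton polytope of its general
element. This polytope is $H$-invariant, so $P=-P$ by (L1). It
contains a non-zero point of $M$. For $u\in N$ set
$$
\|u\|_L=\max_{m\in P}\langle m,u\rangle=
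-\min_{m\in P}\langle m,u\rangle .
$$
By (L3) this is a positive integer for $u\neq 0$. Hence $P$ has
dimension $n$ and $\|\cdot\|_L$ is a norm. Set
$$
\rho=\rho(L)=\min_{0\neq u\in N}\|u\|_L,
$$
and let $u_0\in N$ be a vector at which the minimum is attained. It
is necessarily primitive.\vspace{0.3cm}

{\bf 3.2. The Noether--Fano inequality.} For a normalized system $L$
set
$$
\kappa_L(v)=A(v)-1-\frac{v(L)}{\rho}.
$$
A valuation with $\kappa_L(v)<0$ would be a maximal singularity of
the system. There are no such valuations.

{\bf Proposition 3.1.} (i) {\it If $v$ is of type I, then}
$$
\kappa_L(v)\geq\frac{\|u_w\|_L}{\rho}-1\geq 0 .
$$

(ii) {\it If $v$ is of type II, then $\kappa_L(v)=0$.}

(iii) {\it If $v$ is of type III, then $\kappa_L(v)>0$.}

{\bf Proof.} Assume that $ta\in P-P=2P$, where $t>0$ and
$0\neq a\in M$. Since $P$ is invariant,
$t\,|\langle ha,u_0\rangle|\leq 2\rho$ for every $h\in H$. By (L3)
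we get $t\leq 2\rho/5$. So Proposition 2.1 applies to a general
element of $L$ with $\delta=2\rho/5$. Together with (\ref{ram}), it
gives
$$
e\,v(L)\leq-\|u_w\|_L+\frac25\,\rho\,eA(v),
$$
that is,
$$
\kappa_L(v)\geq\frac35A(v)-1+\frac{\|u_w\|_L}{e\rho}.
$$
We now use Lemma 2.1. For the type I we have $e=1$ and $A(v)\geq 0$,
which proves (i). For the type III we have $A(v)\geq 2$, so that
$\kappa_L(v)\geq 1/5$. For the type II we have $A(v)=1$, and $v(L)=0$
because $L$ has no common factor. Q.E.D.\vspace{0.3cm}

{\bf 3.3. Fibre spaces.} Let us prove Theorem 2 (i). If it fails,
then there are a non-singular projective model $Y$ of $\K$ and a
surjective morphism $\pi\colon Y\to B$ onto a projective variety,
$0<\dim B<n$, whose general fibre is covered by rational curves. Take
the system in $\C(B)\subset\K$ given by a very ample divisor $R$ on
$B$, and normalize it by Lemma 3.1. For the resulting system $L$ we
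have $D_L\sim d\,\pi^*R$ for some $d\geq 1$. By Proposition 3.1 the
divisor
$$
{\rm div}\,\Omega+\frac{1}{\rho}D_L=\sum_E\kappa_L(v_E)E
$$
is effective.

Let $\Gamma$ be a rational curve in a fibre of $\pi$, passing through
a very general point of $Y$. It is not contained in the support of
this divisor, and $(D_L\cdot\Gamma)=0$. Hence
$(K_Y\cdot\Gamma)\geq 0$. However, a rational curve through a very
general point is free \cite[II.3.11]{Kol}, so that
$(K_Y\cdot\Gamma)\leq-2$. This contradiction proves the
claim.\vspace{0.3cm}

{\bf 3.4. Recovering the lattice.} To prove Theorem 2 (ii), we
describe $\kappa_L$ in terms of the field $\K$ alone. Let $L$ be any
system, $\lambda>0$ a rational number and $\omega\neq 0$ a rational
pluricanonical form of weight $m\geq 1$ of the field $\K$. We say
that the pair $(\lambda,\omega)$ is {\it adjoint} to $L$ if
\begin{equation}\label{adj}
\frac{v(\omega)}{m}-\lambda\,v(L)\geq 0
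\end{equation}
for every valuation $v$.

{\bf Lemma 3.2.} {\it Let $L$ be normalized. The least value of
$\lambda$ in an adjoint pair is $1/\rho$. For this value $\omega$ is
a constant multiple of $\Omega^{\otimes m}$, so that the left hand
side of (\ref{adj}) is $\kappa_L(v)$.}

{\bf Proof.} The pair $(1/\rho,\Omega)$ is adjoint by Proposition
3.1. Let $(\lambda,\varphi\,\Omega^{\otimes m})$ be any adjoint pair.
The valuations of type II show that $\varphi\in\C[M]^H$.

Let $v_0$ be the restriction to $\K$ of the toric valuation defined
by $u_0$. It is of type I, so it is unramified, and
$v_0(\Omega)=-1$, $v_0(L)=-\rho$. The inequality (\ref{adj}) becomes
$$
v_0(\varphi)\geq m(1-\lambda\rho).
$$
The set of exponents of $\varphi$ is $H$-invariant. By (L1) and (L3)
we get $v_0(\varphi)\leq 0$, with equality only for a constant
$\varphi$. Both claims follow. Q.E.D.

If $(\lambda,\omega)$ is adjoint to $L$ and $m\lambda/d\in\Z$, then
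$(\lambda/d,c^{m\lambda/d}\omega)$ is adjoint to $cL^d$, and
conversely. The left hand side of (\ref{adj}) is the same for the two
pairs. The condition $m\lambda/d\in\Z$ can be achieved by passing to
a power of $\omega$. So by Lemmas 3.1 and 3.2 we may define
$\kappa_L(v)$ for every system $L$ as the left hand side of
(\ref{adj}) for an adjoint pair with the least $\lambda$. This
definition refers only to the extension $\K/\C$ and the subspace $L$.

{\bf Proposition 3.2.} {\it A valuation $v$ is of type II if and only
if $\kappa_L(v)=0$ for all systems $L$.}

{\bf Proof.} By Proposition 3.1 it is enough to find, for a given
non-zero $u\in N$, a normalized system $L'$ with
$\|u\|_{L'}>\rho(L')$. Let $L$ be any normalized system,
$\varepsilon$ the automorphism from (L2) and $\varepsilon^*$ the dual
automorphism of $N$. The systems $L_i=\varepsilon^i(L)$ are
normalized, and
$$
\rho(L_i)=\rho(L),\qquad
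\|u\|_{L_i}=\|(\varepsilon^*)^iu\|_L .
$$
By (L2) the lattice vectors $(\varepsilon^*)^iu$ are pairwise
distinct, so their norms are unbounded. Q.E.D.

The ring $\C[M]^H$ is the intersection of the valuation rings of type
II. By Proposition 3.2, an isomorphism $\C(M)^H\cong\C(M')^H$ over
$\C$ therefore induces an isomorphism of the affine varieties $T/H$
and $T'/H$, where $T'={\rm Spec}\,\C[M']$.

Let $T^{\circ}\subset T$ be the complement to the finite set of
points with a non-trivial stabilizer. The stabilizers contain no
reflections, so $T^{\circ}/H$ is precisely the non-singular locus of
$T/H$. Since $\pi_1(T^{\circ})=\pi_1(T)=N$, there is an exact
sequence
$$
1\to N\to\pi_1(T^{\circ}/H)\to H\to 1,
$$
which induces the given action of $H$ on $N$. That action is
faithful, so $N$ is the set of elements of $\pi_1(T^{\circ}/H)$ with
a finite conjugacy class. Consequently, an isomorphism
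$T/H\cong T'/H$ gives an isomorphism of the dual lattices
$N\cong N'$, which is equivariant up to an automorphism of $H$.
Dualizing, we obtain the claim (ii). Theorem 2 is proved.

\section{Ideals of the quaternion order}

It remains to prove Theorem 3. We estimate the number of stably free
classes from below, and the number of non-admissible classes from
above.\vspace{0.3cm}

{\bf 4.1. The number of stably free classes.} We return to the
notation of Subsection 0.3. The field $k$ has the degree $g=(p-1)/2$
and the discriminant $d_k=p^{g-1}$. Let $R$ be its ring of integers
and ${\mathfrak p}\subset R$ the prime over $p$. Denote by $h_k$ and
$h_k^+\leq 2^gh_k$ the class number and the narrow class number.

The reduced discriminant of $\OO=\Z[\zeta]\oplus j\Z[\zeta]$ is the
ideal $((\zeta-\zeta^{-1})^2)={\mathfrak p}$. The algebra $D$ is
ramified at all $g$ real places, and $g$ is odd. So $D$ is ramified at
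${\mathfrak p}$, and the order $\OO$ is maximal. For a left or right
fractional ideal $J$, or for an element of $D^*$, we denote by $\Nm$
the absolute norm of the reduced norm. We use the following classical
facts, see \cite{Reiner,Voi} and, for the last sentence of (F2),
\cite{Vig,SV}.

(F1) A non-zero left ideal $I$ satisfies
$I\oplus\OO\cong\OO\oplus\OO$ if and only if $\nrd I$ is trivial in
the narrow class group of $k$.

(F2) Give the class of $I$ the weight $[\OO_r(I)^*:R^*]^{-1}\leq 1$,
where $\OO_r(I)$ is the right order of $I$. By Eichler's mass formula
the sum of all the weights is
$$
\frac{2\,\zeta_k(2)}{(2\pi)^{2g}}\,d_k^{3/2}\,h_k\,(p-1).
$$
All $h_k^+$ fibres of the reduced norm map to the narrow class group
have the same total weight.

(F3) For real $t>2$ the sum $\sum(\Nm J)^{-t}$ over all non-zero left
ideals $J\subset\OO$ equals $\zeta_k(t)\zeta_k(t-1)(1-p^{1-t})$. The
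same is true for right ideals.

By (F1) and (F2), the number of stably free classes is at least
\begin{equation}\label{lower}
(8\pi^2)^{-g}\,p^{3(g-1)/2}.
\end{equation}
\vspace{0.1cm}

{\bf 4.2. Non-admissible classes.} Every non-zero left ideal $I$
satisfies (L1), because $H$ is a subgroup of the multiplicative group
of the division algebra $D$ and $z=-1$ in $D$. It satisfies (L2) as
well: take the multiplication by a unit of infinite order of the
totally real ring $R$. So only (L3) can fail.

{\bf Lemma 4.1.} {\it Assume that $I$ does not satisfy (L3). Set
$I^{-1}=\{b\in D\,|\,Ib\subset\OO\}$. Then there are non-zero
elements $a\in I$ and $b\in I^{-1}$ such that}
$$
\Nm(ab)\leq(40p)^g .
$$

{\bf Proof.} Take non-zero $a\in I$ and $u\in{\rm Hom}(I,\Z)$ with
$|\langle ha,u\rangle|\leq 4$ for all $h\in H$. The formula
$$
\psi(x)=\sum_{h\in H}\langle h^{-1}x,u\rangle\,h
$$
defines a non-zero homomorphism of $H$-modules $I\to\Z[H]$. Its image
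is annihilated by $1+z$ and $\Phi$, so by Lemma 1.3 it lies in
$\OO\theta\cong\OO$. A homomorphism $I\to\OO$ is the right
multiplication by an element of $D$. Thus $\psi(x)=(xb)\theta$ for
some non-zero $b\in I^{-1}$.

Set $y=\psi(a)=\sum y_hh$, so that $|y_h|\leq 4$. The image of $y$ in
$\OO$ is $\bar y=2ab(1-\zeta)$. The real places of $k$ give $g$
distinct irreducible representations $r_i\colon H\to SU(2)$. For each
of them $r_i(y)r_i(y)^*$ is the scalar matrix $\nu_i$, where
$\nu_1,\dots,\nu_g$ are the conjugates of $\nrd\bar y$. The Plancherel
formula for $H$ yields
$$
4\sum_{i=1}^g\nu_i\leq|H|\sum_{h\in H}y_h^2\leq 256p^2 .
$$
By the inequality of the arithmetic and geometric means,
$\Nm\bar y\leq(64p^2/g)^g$. Since $\Nm(2(1-\zeta))=4^gp$, we conclude
that
$$
\Nm(ab)\leq\left(\frac{16p^2}{g}\right)^g\leq(40p)^g .
$$
Q.E.D.

{\bf Proposition 4.1.} {\it The number of non-admissible classes of
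left ideals is at most}
\begin{equation}\label{upper}
2\cdot 4^g\,(40p)^{5g/4}.
\end{equation}

{\bf Proof.} In the notation of Lemma 4.1, $Ib\subset\OO$ is a left
ideal and $aI^{-1}\subset\OO$ is a right ideal. Ideals of a maximal
order are locally principal, so
$$
\Nm(Ib)\,\Nm(aI^{-1})=\Nm(ab).
$$
Hence one of these two ideals has the norm at most $Z=(40p)^{g/2}$.
Each of them determines the class of $I$: the first is isomorphic to
$I$, and the inverse of the second is $Ia^{-1}$.

By (F3) with $t=5/2$, the number of left ideals of norm at most $Z$
does not exceed
$$
Z^{5/2}\,\zeta_k(5/2)\,\zeta_k(3/2)\leq
Z^{5/2}\left(\zeta_{\Q}(5/2)\,\zeta_{\Q}(3/2)\right)^g
\leq 4^gZ^{5/2}.
$$
The same bound holds for right ideals. Q.E.D.\vspace{0.3cm}

{\bf 4.3. End of the proof.} Recall that $g=(p-1)/2$. As
$p\to\infty$, the number (\ref{lower}) is $p^{(3/4+o(1))p}$, whereas
the number (\ref{upper}) is $p^{(5/8+o(1))p}$. So there are at least
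$p^{(3/4+o(1))p}$ admissible stably free classes. For $p$ sufficiently
large this exceeds $16p^2\cdot p^{2p/3}$.

This proves Theorem 3, and with it Theorem 1.

\end{document}
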